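\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Eh}{\mathbb E^h}
\newcommand{\pf}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bc}{\mathbf c}
\newcommand{\pD}{{}^pD}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
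\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\title[Low-lying zeros at prime level]{Low-lying zeros and analytic ranks of cusp forms of prime level over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Katz--Sarnak prediction for the one-level density of cusp forms on $\PGL_2$ of prime level over a fixed field $\Fq(t)$ of characteristic $p$, with Fourier support proportional to $\min(p,\log q)$. Consequently, all but a proportion $O(1/\min(p,\log q))$ of the eigenforms in a Drinfeld modular Jacobian of large prime level have analytic rank at most one. The proof rests on a stability theorem for Hecke transforms of the Whittaker sheaf, microlocalized along the Kostant section.
\end{abstract}

\maketitle

\section{Introduction}

Katz and Sarnak \cite{KS} predict that the low-lying zeros of newforms of large level behave like the eigenvalues near $1$ of large orthogonal matrices. Their density conjecture asserts this for test functions of arbitrary Fourier support. It implies that almost all newforms have analytic rank $0$ or $1$, as Brumer \cite{Br} expected for $J_0(N)$. Under GRH, Iwaniec, Luo and Sarnak \cite{ILS} proved the conjecture for support in $(-2,2)$. With an extra average over the level, the support has been extended to $(-4,4)$ in \cite{BCL}, and to $(-3,3)$ for each root number in \cite{CLM}. Over $\Fq(t)$, support growing with $q$ is known for Dirichlet characters \cite{Saw2} and for quadratic characters \cite{BDPW,MPPRW,Wa}. For cusp forms on $\PGL_2$ of a single level we know of no result in the literature beyond $(-2,2)$.

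In this paper we reach any prescribed support at prime level, over every $\Fq(t)$ of sufficiently large characteristic. The field stays fixed while the level grows. For a given $q$ our support is bounded, so the full conjecture for that $q$ remains open.

\subsection{Statement of the main results}
Let $X=\mathbb P^1$ over $\Fq$, of odd characteristic $p$, and let $\pf\ne\infty$ be a place. We consider the level
\[
N=\pf+N_0,\qquad N_0\in\{0,\infty\},\qquad n=\deg N,\qquad r=n-4 .
\]
Let $\pi$ be a cuspidal representation of $\PGL_2$ over $\Fq(t)$ whose conductor divides $N$. By the Langlands correspondence and the Riemann hypothesis \cite{Laf,De}, $\pi$ is tempered and
\[
L(\tfrac12+s,\pi)=\det(1-q^{-s}\Theta_\pi)
\]
for an orthogonal matrix $\Theta_\pi$. Its size is $r$, or $r-1$ for the oldforms that occur when $N_0=\infty$. The \emph{harmonic average} is
\[
\Eh[F]=\sum_f|\Wh(f)|^2F(\pi_f)\Big/\sum_f|\Wh(f)|^2 .
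\]
Here $f$ runs over an orthonormal basis of cuspidal eigenforms of level $N$, and $\Wh(f)$ is the first Whittaker coefficient. On newforms the weight is proportional to $1/L(1,\pi,\mathrm{Ad})$. Throughout, $c$ and $C$ denote small and large positive absolute constants.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Fix $q$ and put $\sigma=c\min(p,\log q)$. Let $\phi$ be even and continuous, with $\phi(x)\ll(1+x^2)^{-1}$ and $\hat\phi$ supported in $[-\sigma,\sigma]$. Then
\[
\lim_{\deg\pf\to\infty}\Eh\Big[\sum_{L(1/2+i\gamma,\pi)=0}\phi\Big(\frac{r\gamma\log q}{2\pi}\Big)\Big]=\hat\phi(0)+\frac{\phi(0)}2 .
\]
\end{theorem}

\begin{corollary}\label{cor:rank}
As $\deg\pf\to\infty$, the unweighted proportion of newforms of conductor $N$ with $\ord_{s=1/2}L(s,\pi)\ge2$ is at most $1/(2\sigma)+O(q^{-1/2})+o(1)$. Among the eigenforms occurring in the Drinfeld modular Jacobian $J_0(\pf)$, it is at most $1/\sigma+O(q^{-1/2})+o(1)$.
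\end{corollary}

Both statements follow from a form of the ratios conjecture. Put $x_v=(q^{-1/2}x)^{\deg v}$ and $y_v=(q^{-1/2}y)^{\deg v}$. Let $\lambda(v)$ be the unitarily normalized Hecke operator at $v$. Define operators $\bc_{j,k}$ and numbers $z_{j,k}$ by
\begin{equation}\label{eq:def}
\sum\bc_{j,k}y^jx^k=\prod_{v\nmid N}\frac{1-\lambda(v)y_v+y_v^2}{1-\lambda(v)x_v+x_v^2},\qquad
\sum z_{j,k}y^jx^k=\prod_{v\nmid N}(1-x_vy_v+y_v^2).
\end{equation}
The second product is the Sato--Tate average of the first.

\begin{theorem}\label{thm:ratio}
If $n\ge C$, $k\le r+1$ and $j+k\le cn\min(p,n)$, then $\Eh[\bc_{j,k}]=z_{j,k}+O(C^{n+j}q^{-cn})$, with an absolute implied constant.
\end{theorem}

\subsection{Overview and proof strategy}
In Section \ref{sec:aut} we write $\Eh[\bc_{j,k}]$ as a Whittaker coefficient. The Petersson formula evaluates it for $j+k<2n-4$, which accounts for the support $(-2,2)$.

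In Section \ref{sec:hecke} we express this coefficient through the cohomology of a sheaf on the Hitchin base. Away from a locus of large codimension, the sheaf is governed by Hecke modifications at the zeros of a quadratic differential. The characteristic has to be large only to bound this locus.

In Section \ref{sec:stab} we compare the sheaf with a local model that yields $z_{j,k}$. The local model contains configurations with more active zeros than one differential can have. We show that all configurations with many active zeros have no cohomology in high degree, because of a relation that appears when two zeros collide.

Several ideas come from earlier work. Deducing power savings for large $q$ from stability in a linear range goes back to Ellenberg, Venkatesh and Westerland \cite{EVW}. Cohomological approaches to such averages, through singular loci and Higgs bundles, are due to Sawin \cite{Saw0,Saw1,Saw2}. Nadler and Taylor \cite{NT} describe the Whittaker functional microlocally in the Betti setting. We use Hecke stacks whose legs may meet the level, as studied by Yun and Zhang \cite{YZ} and, for arbitrary level, by Bieker \cite{Bi}.

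\section{Automorphic forms, $L$-functions and the Petersson formula}\label{sec:aut}

\subsection{The Whittaker function}\label{ss:whit}
In this subsection $N$ may be any reduced divisor of degree $n\ge5$. Let $\cX$ be the stack obtained from $X$ by taking a square root of $N$, and let $\omega=\omega_X(N/2)$ be its canonical bundle. Then $H^0(\omega)=H^0(\omega^{-1})=0$ and $H^1(\omega)=\A^1$. The \emph{Hitchin base}
\[
B=H^0(\cX,\omega^2)=H^0(X,\omega_X^2(N))
\]
is the space of polynomials of degree at most $r$. Its dimension is $b=r+1$.

Let $\Bun$ classify rank two bundles on $\cX$ with both characters of $\mu_2$ occurring at each stacky point, modulo twists by line bundles from $X$. This is the stack of $\PGL_2$-bundles with $\Gamma_0(N)$-level structure. Automorphic forms of level $N$ are functions on $\Bun(\Fq)$, which carries the measure $1/|\mathrm{Aut}|$.

The extensions $0\to\omega\to E_s\to\cO\to0$, for $s\in\A^1$, form a Harder--Narasimhan stratum $\A^1/\Gm\subset\Bun$. Let $w$ be the function supported on this stratum with $w(E_0)=1-q^{-1}$ and $w(E_s)=-q^{-1}$ for $s\neq 0$. For a nontrivial additive character $\psi$ we have
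\[
\Wh(f)=\sum_{s\in\Fq}\psi(s)f(E_s)=\frac{\langle f,w\rangle}{\langle w,w\rangle},\qquad \langle w,w\rangle=q^{-1}.
\]
For an effective divisor $m$ prime to $N$, let $\lambda(m)$ be $q^{-\deg m/2}$ times the sum over all subsheaves with determinant divisor $m$.

\begin{lemma}\label{lem:diag}
If $\deg m<2n-4$, then $\Wh(\lambda(m)w)$ is $1$ for $m=0$ and $0$ otherwise.
\end{lemma}
\begin{proof}
By parity we may assume $\deg m=2D>0$. Up to a constant, $\lambda(m)w(E_{s'})$ is the sum over $s$ of $\psi(s)$ times the number of maps $E_s(-D)\to E_{s'}$ with determinant divisor $m$. These maps are triangular, because $H^0(\omega^{-1}(D))=H^0(\cO(D+2-n))=0$. Since $H^1(\omega(D))=0$, those with given diagonal entries form a torsor under $H^0(\omega(D))$. So their number does not depend on $s$.
\end{proof}

\subsection{The Eisenstein spectrum}
Now let $N=\pf+N_0$.

\begin{lemma}\label{lem:eis}
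The non-cuspidal part $w^{\rm Eis}$ of $w$ lies in the continuous spectrum, and $\|w^{\rm Eis}\|^2\le16q^{3-n}\|w\|^2$. If $N_0=\infty$ and $n\ge C$, the oldforms have total harmonic weight $O(1/q)$.
\end{lemma}
\begin{proof}
For $v\mid N$, consider the degeneracy map given by lower modification along the level structure at $v$. All $E_s$ have the same image, as $H^1(\omega(v))=0$. The fibre over this image contains each $E_s$ equally often, and one more unstable bundle. Since $\sum_sw(E_s)=0$, the function $w$ is orthogonal to the Atkin--Lehner translate of every function unramified at $v$. In particular it is orthogonal to the one-dimensional representations.

In a tempered unramified representation, the cosine of the angle between the spherical vector and its Atkin--Lehner translate is at most $2|v|^{1/2}/(|v|+1)$. So an Iwahori-fixed vector orthogonal to the translate has squared norm at most $4$ times that of its spherical projection.

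The non-cuspidal spectrum of level $N$ is everywhere unramified. On each underlying bundle, $w$ is supported on at most $q^3$ of the more than $q^n$ level structures. The first bound follows by Cauchy--Schwarz. On the support of $w$, the level structure at $\pf$ determines the subbundle $\omega$, hence the level structure at $\infty$. This gives the second bound in the same way.
\end{proof}

So there is $\eta\le16q^{3-n}$ such that every unramified Hecke operator $T$ satisfies
\begin{equation}\label{eq:pet}
\Wh(Tw)=(1-\eta)\Eh[T]+O(\eta\|T\|_{\rm Eis}),
\end{equation}
where $\|T\|_{\rm Eis}$ is the norm on the continuous spectrum. There the $L$-function is $Z(q^{-1/2}zx)Z(q^{-1/2}z^{-1}x)$, with $|z|=1$ and $Z(u)=(1-u)^{-1}(1-qu)^{-1}$. Together with the Riemann hypothesis for cusp forms this gives, for $k\le r+1$,
\begin{equation}\label{eq:norms}
\|\bc_{j,k}\|_{\rm cusp}\le C^{n+j},\qquad \|\bc_{j,k}\|_{\rm Eis}\le C^{n+j}q^{k/2+1}.
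\end{equation}

\subsection{A complexity bound}

\begin{lemma}\label{lem:betti}
Computed over $\mathbb F_{q^e}$, the number $\Wh(\bc_{j,k}w)-z_{j,k}$ is a sum of at most $C^{n+j+k}$ terms $\pm\beta^e$, with the $\beta$ independent of $e$.
\end{lemma}
\begin{proof}
Up to a power of $q$, the operator $\bc_{j,k}$ is a sum of $\mu(m_1)\lambda(m_1)\lambda(m_3)$. The sum runs over $m_1,m_2,m_3$ prime to $N$, with $m_1+m_2$ reduced, $\deg(m_1+2m_2)=j$ and $\deg m_3=k$. Fix the degrees and the multiplicities at $\infty$, and regard the divisors as monic polynomials.

Expand $\lambda(m_1)\lambda(m_3)=\sum_{h\mid(m_1,m_3)}\lambda(m_1m_3/h^2)$. Each $\Wh(\lambda(m)w)$ is a combination of numbers of maps $E_s(-D)\to E_{s'}$, taken up to scalars, with $s,s'\in\{0,1\}$ and determinant proportional to $m$. Coprimality and squarefreeness are expressed by B\'ezout identities with unique solutions. For squarefree $m$, Pellet's formula shows that $\mu(m)$ is $\sum_{u\bmod m}\psi(\Tr u^2)$ divided by a power of the negative of the quadratic Gauss sum. Here $\Tr u^2$ is the top coefficient of $u^2m'$ modulo $m$.

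We obtain polynomially many exponential sums, each with $O(n+j+k)$ variables and equations of bounded degree. Their total Betti numbers are at most $C^{n+j+k}$ by \cite[Theorem 12]{Ka1}. The number $z_{j,k}$ is the subsum with $m_1=m_3=h$.
\end{proof}

\section{Hecke stacks with $\Gamma_0(N)$-level structure and microlocalization}\label{sec:hecke}

In this section $N$ is any reduced divisor of degree $n\ge5$ containing $N_0$. We fix $\Ql\cong\mathbb C$.

\subsection{Nearby cycles}
For a complex $K$ and a function $f$, let $\Psi(K,f)$ be the nearby cycles at $\hbar=0$ of $K\otimes\cL_\psi(f/\hbar)$. A fixed lift of Frobenius acts on it. This functor is perverse $t$-exact, and it commutes with smooth pullback, proper pushforward and external products \cite[\S4]{Il}. It vanishes where $f$ is locally acyclic relative to $K$. In particular it vanishes where $df$ is not in the singular support $SS(K)$ of \cite{Be}.

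We use three facts from Verdier \cite{Ve}. The specialization of $K$ along a smooth subvariety is monodromic. Its restriction to the zero section is the restriction of $K$. Finally, a monodromic complex on a vector bundle with projection $\pr$ and zero section $0$ satisfies
\begin{equation}\label{eq:contr}
\pr_*K=0^*K,\qquad \pr_!K=0^!K .
\end{equation}

Put $S=H^1(\ad E_0)=H^1(\omega)\oplus H^1(\omega^{-1})$, with coordinates $(s,\gamma)$. The group $\Gm=\mathrm{Aut}(E_0)$ acts with weights $(1,-1)$. Regluing $E_0$ at a point by an upper and a lower unipotent matrix gives an invariant map $S\to\Bun$ with $(s,0)\mapsto E_s$. It is smooth on an invariant neighbourhood $S^\circ$ of $0$. The dual of $S$ is the space $\A^1\times B$ of Higgs fields on $E_0$, and $(1,\alpha)$ corresponds to
\[
\varphi_\alpha=\begin{pmatrix}0&\alpha\\1&0\end{pmatrix}.
\]
For a $\Gm$-equivariant complex $K$ on $M\times S^\circ$, where $M$ is a parameter space, put
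\[
\mu K=\Psi\big(K,s+\langle\alpha,\gamma\rangle\big)[b](b),\qquad \Wh(K)=\pr_{M!}\big(K|_{\gamma=0}\otimes\cL_\psi(s)\big).
\]

\begin{lemma}\label{lem:mu}
The complex $\mu K$ is supported on $M\times\{0\}\times B$ and is monodromic in $\alpha$. The functor $\mu$ is $t$-exact, and $\pr_{M!}\mu K[b]=\Wh(K)$.
\end{lemma}
\begin{proof}
Let $\xi$ range over the whole dual of $S$, and extend $K\otimes\cL_\psi(\langle v,\xi\rangle/\hbar)$ by zero to the projective closure of $S$. Near a point $v\ne0$, a linear change in $\xi$ turns the kernel into $\cL_\psi(\xi_1/u)$, where $u$ depends only on $(v,\hbar)$. The extension by zero of this sheaf is universally locally acyclic over the $u$-line \cite[2.4.4]{KL}. Hence the nearby cycles are supported on $v=0$, and they equal those of $\hat K(\xi/\hbar)$, where $\hat K$ is the Fourier transform. The same argument shows that the Fourier transform commutes with nearby cycles.

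By equivariance we may restrict to $\xi=(1,\alpha)$, and $\hat K(1/\hbar,\alpha/\hbar)=\hat K(1,\alpha/\hbar^2)$. Let $K'$ be obtained by integrating $K\otimes\cL_\psi(s)$ over $s$. Then $\mu K$ is a twist of the Fourier transform of the specialization of $K'$ along $\gamma=0$. Integrating over $\alpha$ restricts this specialization to $\gamma=0$.
\end{proof}

\subsection{Hecke sheaves}
Let $\Hk_d$ classify inclusions $\cE\subset\cE'$ of bundles as in \S\ref{ss:whit} whose determinant divisor has degree $d$. The points of this divisor are the \emph{legs}. The projections $\pr,\pr'\colon\Hk_d\to\Bun$ are proper, smooth of relative dimension $2d$, and \'etale locally trivial, since their fibres are Quot schemes of torsion quotients on $\cX$. For $d=1$ the fibre over a point of $N$ is a union of two lines meeting transversally, compare \cite[Proposition 3.4]{YZ} and \cite{Bi}.

Take the intersection complex of $\Hk_d\times_{X^{(d)}}X^d$, normalized to be generically $\Ql[2d](d)$. By the decomposition theorem \cite{BBD}, it is a summand of the direct image from the smooth stack of flags $\cE=\cE_0\subset\dots\subset\cE_d=\cE'$. Away from $N$ it is the whole direct image, namely the Satake sheaf of $d$ copies of the standard representation $V$ \cite{MV}. Let $I_d$ be its extension by zero from the locus where no leg lies in $N_0$.

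We twist the natural action of $S_d$ by the sign character. For $j+k=d$, let $I_{j,k}$ on $\Hk_d$ be the part of the direct image of $I_d$ that is symmetric in the first $j$ legs and antisymmetric in the other $k$. Away from $N$ its trace function is the kernel of $(-1)^j\bc_{j,k}$. When the legs split into disjoint groups, $I_{j,k}$ is a sum of external products of sheaves $I_{j',k'}$.

Let $W$ be the $*$-extension of $\Ql[1](1)$ from the open point of $\A^1/\Gm$, extended by zero to $\Bun$. It has trace function $w$ and weights $\le0$. It is an extension of the delta sheaf $\delta$ at $E_0$ by the constant sheaf $\Ql[1](1)$ on the stratum.

Let $d=2D$ and $H=\Hk_d\times_{\pr',\Bun}S^\circ$. Define
\[
P=\pr'_!(I_{j,k}\otimes\pr^*W)\ \text{ on }S^\circ,\qquad
\Phi=\Psi\big(I_{j,k}\otimes\pr^*W,\,s+\langle\alpha,\gamma\rangle\big)[b](b)\ \text{ on }H\times B .
\]
Then $P$ has weights $\le0$, and $\mu P$ is the direct image of $\Phi$.

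\begin{lemma}\label{lem:supp}
Assume $\alpha\ne0$ or $D<n-2$. A point of the support of $\Phi$ over $\alpha$ lies over $0\in S^\circ$, and its inclusion has the form
\[
x+y\varphi_\alpha\colon E_0(-D)\to E_0,\qquad x\in H^0(\cO(D)),\quad y\in H^0(\omega^{-1}(D)).
\]
All its legs outside $N_0$ are zeros of $\alpha$. Over such $\alpha$ we may replace $W$ by $\delta$. The same holds for $I_d$. In that case the part antisymmetric in two legs vanishes where both lie at one simple zero of $\alpha$ outside $N$.
\end{lemma}
\begin{proof}
We may work on the stack of flags. Suppose first that no leg lies in $N_0$. At a point of the support, the differential of $s+\langle\alpha,\gamma\rangle$ lies in the pullback of $SS(W)$. Differentiating in $\alpha$ and along $\Gm$-orbits gives $\gamma=s=0$. So the pullback of $\varphi_\alpha$ equals the pullback of a Higgs field $\varphi\in SS(W)$ on $\cE$.

By Serre duality, the cotangent space of the stack of flags is the first hypercohomology of
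\[
\bigoplus\mathcal Hom(\cE_i,\cE_{i-1})\otimes\omega\longrightarrow\bigoplus\mathcal End(\cE_i)\otimes\omega .
\]
The equality of covectors therefore says that $\varphi$ and $\varphi_\alpha$ agree generically, and that $\varphi_\alpha(\cE_i)\subset\cE_{i-1}\otimes\omega$. Taking determinants, the divisor of each step divides $\alpha$. Using flags with one step of degree two gives the last assertion.

Along the normal crossings divisor where a leg lies in $N_0$, the singular support also involves conormal vectors. These kill all deformations that are trivial near $N_0$. So the same conclusions hold with poles allowed along $N_0$.

Since $\cE$ lies in the closure of the stratum, there is a nonzero map $\tau\colon\omega(-D)\to\cE$. The section $\tau\wedge\varphi\tau$ of $\cO$ is a constant. It is nonzero if $\alpha\neq0$, because an eigenvalue of $\varphi$ would lie in $H^0(\omega)=0$. It is also nonzero if $D<n-2$, because $\tau$ then lands in $\omega\subset E_0$. Hence $\tau$ has no zeros, so $\cE$ lies in the stratum, and $\varphi$ is not conormal to it. Only $\delta$ can then contribute, and $\cE\cong E_0(-D)$. We rescale this isomorphism so that $\varphi=\varphi_\alpha$. The inclusion then commutes with $\varphi_\alpha$.
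\end{proof}

\subsection{Good differentials}
Write $L_v$ for the Lie derivative along a local vector field $v$ on $\cX$, that is, a local section of $\omega^{-1}$.

\begin{definition}\label{def:good}
A nonzero $\alpha\in B$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(a)] There is no $(x,y)$ as in Lemma \ref{lem:supp} with $y\ne0$ such that all zeros of $x^2-\alpha y^2$ are zeros of $\alpha$ or lie in $N_0$.
\item[(b)] For every effective divisor $A$ of degree $D$, the space $\omega^2|_A$ is spanned by $B$ and the $L_v\alpha$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:good}
If $n\ge C$ and $d\le pn/20$, there is an open cone $B^\circ\subset B$ of good points with $\dim(B-B^\circ)\le b-n/24$.
\end{proposition}
\begin{proof}
Let $r-\rho$ be the number of simple zeros of $\alpha$ outside $N$, and let $\Sigma$ be the set of its other zeros. The locus with given $\rho$ has dimension at most $b-\rho/2$. So it suffices to bound the bad $\alpha$ with $\rho\le n/12$. Write $\alpha=u(t)\,dt^2$, and let $C_\alpha$ be the double cover of $X$ defined by $\sqrt u$, with involution $f\mapsto\bar f$. It is connected, since $\alpha$ does not vanish on all of $N$. We attach to each bad $\alpha$ a nonconstant function $f$ on $C_\alpha$ of degree at most $d$.

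If (a) fails, put $f=(x+y\sqrt\alpha)/(x-y\sqrt\alpha)$. Then $f\bar f=1$, and the divisor of $f$ lies over $\Sigma$. We have $f\ne1$ because $y\ne0$. If $f=-1$, then $x=0$, so $x^2-\alpha y^2$ vanishes on $N$. Then $\alpha$ vanishes on $N-N_0$, which has degree greater than $r$. This is impossible, so $f$ is nonconstant.

If (b) fails, Serre duality gives a nonzero $\theta\in H^0(\omega^{-1}(A))$ whose residue pairing with every $L_v\alpha$ vanishes. We have $\mathrm{Res}(\theta L_v\alpha+vL_\theta\alpha)=0$, so $L_\theta\alpha\in B$. Put $f=\theta\sqrt\alpha$. Then $\bar f=-f$ and $df=L_\theta\alpha/(2\sqrt\alpha)$. Hence the principal parts of $f$ contain at most $\rho$ exponents prime to $p$, all over $\Sigma$. They contain at most $d/p$ exponents divisible by $p$.

Take a generic point of an irreducible family of pairs $(\alpha,f)$, with the scale of $\alpha$ normalized. Let $K$ be the field generated over $\overline{\mathbb F}_p$ by the zeros of $\alpha$ and the coefficients of $f$. Its transcendence degree is the dimension of its space of derivations. Extend a derivation $\partial$ by $\partial t=0$. Suppose that $\partial$ kills the points of $\Sigma$. In case (b), suppose also that it kills the poles of $f$ and the coefficients of its principal parts. These are at most $2\rho+2d/p$ linear conditions.

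Then $\partial f/f$ in case (a), or $\partial f$ in case (b), is an odd function on $C_\alpha$. It is regular except for simple poles over the $r-\rho$ simple zeros of $\alpha$ outside $N$. The curve has at least $n-\rho>r-\rho$ other branch points, so such a function is zero. Hence $\partial f=0$.

Let $z$ be a simple zero outside $N$ that is not a pole of $f$, and suppose $\partial z\ne0$. Expand $f=f_0+f_e\tau^e+\cdots$ in $\tau=\sqrt{t-z}$, with $f_e\neq0$ and $f_0\in\{0,\pm1\}$. The coefficient of $\tau^{e-2}$ in $\partial f$ is $-ef_e\,\partial z/2$, so $p\mid e$. At most $2d/p$ zeros $z$ have $p\mid e$. If $\partial$ kills these as well, it kills all of $K$.

The bad locus with given $\rho\le n/12$ therefore has dimension at most $1+2\rho+4d/p\le n/2$.
\end{proof}

\section{Stability of cohomology and the key estimate}\label{sec:stab}

\subsection{The local model}
Let $Y$ be the smooth projective scheme of upper modifications of $E_0$ of degree $d=2D$. It carries the perverse sheaf $I_{j,k}$. The modifications $E_0\subset E_0(A)$ form a subscheme $Y_0\cong X^{(D)}$. We also view $Y_0$ inside $H$, as the locus $y=0$ of Lemma \ref{lem:supp}. The conormal bundle $\mathcal N$ of $Y_0$ in $Y$ has fibres $(\ad E_0\otimes\omega)|_A$. Let
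\[
\cK=\{(A,\alpha):\alpha\in\omega^2|_A\}\subset\mathcal N
\]
be the Kostant slice, embedded by $\alpha\mapsto\varphi_\alpha$. Restriction of differentials gives a map $i\colon Y_0\times B\to\cK$. By a \emph{coordinate change} we mean an \'etale local automorphism of $\cX$ near $A$.

\begin{proposition}\label{prop:model}
There is a perverse sheaf $\Phi_\cK$ on $\cK$ with the following properties.
\begin{enumerate}
\item It depends only on the germ of $(X,N,N_0)$ near $A$ and is equivariant under coordinate changes. Where $A$ splits into disjoint parts, it is a sum of external products of such sheaves.
\item Near each point $(A,\alpha)$ satisfying Definition \ref{def:good}(b), we have $\Phi=i^!\Phi_\cK[D-b]$, compatibly with Frobenius. There the map $i$ is transversal to the orbits of coordinate changes.
\item It is monodromic. On its support, every point of $A$ outside $N_0$ is a zero of $\alpha$.
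\item The complex $R\Gamma_c(\cK_A,\Phi_\cK)[D]$ has weights $\le0$. It is zero if $I_{j,k}$ vanishes over $2A$. If $A$ is prime to $N$, its trace is the contribution of the divisor $2A$ to $(-1)^jz_{j,k}$. Divisors not of the form $2A$ do not contribute to $z_{j,k}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose local equations $f_1,\dots,f_{3D}$ for $Y_0$. As in Lemma \ref{lem:mu}, the sheaf $\Psi(I_{j,k},\sum\xi_af_a)[3D](3D)$ is supported on $Y_0\times\A^{3D}=\mathcal N$. It is a twist of the Fourier transform of the specialization of $I_{j,k}$ along $Y_0$. So these sheaves glue to a perverse sheaf on $\mathcal N$. It is compatible with products and equivariant under local automorphisms of the pair $(\cX,E_0)$. The slice $\cK$ is transversal to the orbits of local automorphisms of $E_0$. We let $\Phi_\cK$ be the $!$-restriction to $\cK$, shifted by $2D$. This gives (1).

The scheme $Y\times_{\Bun}S^\circ$ is smooth of relative dimension one over $Y$. It is also a $\Gm$-torsor over the locus $\cE\cong E_0(-D)$ in $H$. A local section over $Y$ extending the tautological one over $Y_0$ identifies this locus \'etale locally with $Y$. It gives a map $v\colon Y\to S^\circ$ vanishing on $Y_0$, whose conormal derivative restricts Higgs fields to $A$. Write $v=Mf$ for a matrix of functions $M$. Then $s+\langle\alpha,\gamma\rangle$ is the pullback of $\sum\xi_af_a$ under
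\[
Y\times B\to Y\times\A^{3D},\qquad(y,\alpha)\mapsto\big(y,M(y)^t(1,\alpha)\big).
\]
On $Y_0\times B$ this map is $i$.

Choose a smooth family $G$ of local automorphisms of $(\cX,E_0)$ that is submersive onto jets of high order. It acts on $Y\times\A^{3D}$, preserving $I_{j,k}$ and $\sum\xi_af_a$. Condition (b) says that $G\times Y\times B\to Y\times\A^{3D}$ is smooth at our point. Smooth base change now gives the isomorphism in (2) locally. Any two choices of the section, of $f$ and of $M$ are joined by a smooth connected family, and the construction works in families. Smooth pullback with connected fibres is fully faithful on perverse sheaves. So the local isomorphisms agree on overlaps and glue.

To prove (3) and (4), enlarge $N$ away from $A$ until $D<n-2$. By (1) this does not change $\Phi_\cK$ near $A$. Now $B\to\omega^2|_A$ is onto, and $y=0$ in Lemma \ref{lem:supp}. Apply Lemma \ref{lem:mu} with the divisor of legs as parameter. It proves (3), and it identifies $R\Gamma_c(\cK_A,\Phi_\cK)[D]$ with $\Wh$ of the Hecke transform of $W$ at the divisor $2A$. This complex has weights $\le0$, and Lemma \ref{lem:diag} computes its trace. The last assertion is clear from \eqref{eq:def}.
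\end{proof}

\subsection{Collision of two zeros}
For an integer $\kappa\ge1$, let $\mathcal P_\kappa$ be the space of pairs $(\varpi,\alpha)$ with $\varpi\in(X-N)^{(2)}$ and $\alpha\in\omega^2(-\varpi)|_{(\kappa-1)\varpi}$. It has dimension $2\kappa$ and maps to $\cK$ by $A=\kappa\varpi$. Let $\iota\colon\Delta\to\mathcal P_\kappa$ be the divisor where $\varpi$ is a double point.

\begin{lemma}\label{lem:double}
Let $j+k=4\kappa$, and let $G$ be the pullback of $\Phi_\cK$ to $\mathcal P_\kappa$. Then $\iota^!G\in\pD^{\le0}$ at the generic point of $\Delta$.
\end{lemma}
\begin{proof}
We have $G\in\pD^{\le0}$. So we must show that there is no nonzero map $G\to\Ql[2\kappa]$ on the strict henselization at that point. Enlarge $N$ so that $2\kappa<n-2$, and work over the part of $B$ where $\alpha$ has no zero on $N$. For even $m\le4\kappa$, let $Q_m$ be the direct image to $B$ of the sheaf $\Phi$ formed with $I_m$, keeping only the summand with no leg on $N$. Thus $Q_0=\Ql[b](b)$. \'Etale locally, $Q_m$ splits according to the zero of $\alpha$ at which each leg lies.

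Fusion and the maps $1\to V\otimes V\to1$ give creation and annihilation maps
\[
\cup\colon Q_m\to Q_{m+2},\qquad\cap\colon Q_{m+2}\to Q_m,
\]
compare \cite{MV} and \cite[\S5]{VLaf}. They satisfy the relations of Brauer diagrams without closed loops. Because of our sign twist, the pairing is symmetric. They create or remove two legs at one point, so they can be localized at any group of zeros.

By Lemma \ref{lem:supp}, exchanging two legs at a simple zero is the identity. Bending one strand of this relation gives $\cup\cap=\mathrm{id}$ at that zero. Hence, where all zeros are simple, each summand of $Q_m$ is a quotient of $Q_0$ by local creation maps. The local loop $\cap\cup$ on $Q_0$ is idempotent, and by monodromy it is the same at all zeros. If it is $0$, then $G$ vanishes generically and we are done. So assume it is $1$.

Work near the generic point of the discriminant in $B$, with the summand of $Q_m$ whose legs lie at the two colliding zeros. Its generic stalk has a basis $\xi_J$, where $J\subset\{1,\dots,m\}$ is the set of legs at the first zero and $|J|$ is even. The group $S_m$ permutes this basis, and monodromy sends $J$ to its complement. Say that a linear form on this stalk \emph{extends} if it comes from a map to the constant sheaf.

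A nonzero map $G\to\Ql[2\kappa]$ gives a nonzero form for $m=4\kappa$ that extends and is supported on $|J|=2\kappa$. It is invariant under complementation. The space of such forms is the sum of the representations $[4\kappa-a,a]$ of $S_{4\kappa}$ with $a$ even and $0\le a\le2\kappa$. On the other hand, $I_{j,k}$ involves only hook partitions. So $a=0$, and the indicator function of $|J|=2\kappa$ extends.

Composing with $2\kappa-2$ creation maps gives a form for $m=4$ that extends. Its values are
\[
\binom{2\kappa-2}{\kappa}\ \text{ on }|J|\in\{0,4\},\qquad\binom{2\kappa-2}{\kappa-1}\ \text{ on }|J|=2.
\]
The sum of the three ways of annihilating four legs also extends, and has the values $3$ and $1$. These two forms are linearly independent. Therefore the indicator function of $|J|\in\{0,4\}$ extends.

This last form is symmetric, and it factors through the closed branch $A=2z$ of the support. On that branch, the sheaf $\Phi$ for $(j,k)=(4,0)$ is constant of rank one where $z$ is a simple zero. We have just shown that its trivialization extends across $\alpha'(z)=0$. For general $z$, the support of $\Phi_\cK$ in $\cK_{2z}$ is the line with coordinate $\alpha'(z)$. So $\Phi_\cK$ has a nonzero constant quotient on this line, and $R\Gamma_c(\cK_{2z},\Phi_\cK)\ne0$.

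But over the divisor $4z$, the sheaf $I_{4,0}$ is the Satake sheaf of $\bigwedge^4V=0$. This contradicts Proposition \ref{prop:model}(4).
\end{proof}

\subsection{The stability theorem}
Assume from now on that $n\ge C$ and $2n-4\le d\le cn\min(p,n)$. Put $h=\lfloor n/24\rfloor$. By Lemma \ref{lem:supp}, the restriction of $\Phi$ over $B^\circ$ is perverse, and its support lies in $Y_0\times B^\circ$ and is finite over $B^\circ$. A superscript $>h$ denotes the closed subset where $R=\gcd(A,\alpha)$ has degree greater than $h$.

\begin{proposition}\label{prop:van}
For $a<h/21-1$ we have $H_c^{D-a}(\cK^{>h},\Phi_\cK)=0$ and $H_c^{b-a}((Y_0\times B^\circ)^{>h},\Phi)=0$.
\end{proposition}
\begin{proof}
We treat both cases together, and put $\delta=D$ or $\delta=b$ respectively.

\emph{Step 1: slopes.} On the support, every point $z\notin N_0$ of $A$ has a slope $\kappa=\ord_zA/\ord_zR$. Fix $t=\deg R$ and the multiplicities of $A$ and $R$ at $N_0$. Then $\sum_{z\notin N_0}(\ord_zA)^2/\ord_zR$ can only decrease under specialization. It decreases strictly unless only points of equal slope collide. So the support is stratified by the loci on which the part $R_\kappa$ of each slope has constant degree $t_\kappa$. It suffices to treat one stratum.

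The divisor $R_\kappa$ is a multiple of the denominator $v_\kappa$ of $\kappa$. Put $T=\prod_\kappa X^{(t_\kappa/v_\kappa)}$. Let $\mathcal V\to T$ be the vector bundle with fibre $\omega^2(-R)|_{A-R}$ in the first case and $H^0(\omega^2(-R))$ in the second. The stratum is universally homeomorphic to an open subset of $\mathcal V$, and $\dim\mathcal V=\delta-t+\dim T$.

If the integral slopes account for at most half of $R$, then $\dim\mathcal V\le\delta-h/4$ and we are done. Otherwise, note that there are at most $\sqrt d\le h/6$ integral slopes. So we can mark $l=\lfloor h/6\rfloor$ pairs of points, each inside a single $R_\kappa$ with $\kappa$ integral. This replaces $T$ by a finite flat cover $(X^{(2)})^l\times T'$. Let $K$ be the pullback of our sheaf, extended by zero to $\mathcal V$. It is monodromic and lies in $\pD^{\le0}$. It suffices to show that $H_c^u(\mathcal V,K)=0$ for $u>\delta-2l/7$.

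For $J\subset\{1,\dots,l\}$, let $\iota_J$ denote the inclusion of the locus where exactly the pairs in $J$ are double points, both in $T$ and in $\mathcal V$. Write $T_J$ for this locus in $T$, and put $K_J=\iota_J^!K\in\pD^{\le|J|}$. The variety $T$ is projective, and $\iota_J^!$ commutes with $\pr_!$ by \eqref{eq:contr}. Hence $R\Gamma_c(\mathcal V,K)$ is an iterated extension of the complexes $R\Gamma(T_J,\pr_!K_J)$. We bound these in two ways.

\emph{Step 2: pairs outside $J$.} The complement of the diagonal conic in $X^{(2)}$ is affine. So $T_J$ is affine over a projective variety of dimension $\dim T-|J|-2(l-|J|)$. By Artin's vanishing theorem,
\begin{equation}\label{eq:b1}
H^u(T_J,\pr_!K_J)=0\qquad\text{for }u>\delta-2(l-|J|).
\end{equation}

\emph{Step 3: pairs in $J$.} Consider first the case of $\cK$. Near a point where a marked pair is disjoint from $N$ and from the rest of $R$, the space $\mathcal V$ has a factor $\mathcal P_\kappa$. By Proposition \ref{prop:model}(1), $K$ is there a sum of external products. Their factors on $\mathcal P_\kappa$ agree with the sheaves $G$ of Lemma \ref{lem:double} near the generic point of $\Delta$. So these factors have $\iota^!$ in $\pD^{\le0}$ outside a proper closed subset of $\Delta$, which is invariant under coordinate changes.

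Call a pair in $J$ \emph{exceptional} if it lies in this subset, or if it meets $N$ or the rest of $R$. Near a point with at most $g$ exceptional pairs we have $K_J\in\pD^{\le g}$. Having $g_1$ exceptional pairs of the first kind is a condition of codimension at least $g_1$. Having $g_2$ of the second kind is a condition of codimension at least $g_2/2$. Hence, for $g\ge0$, the support of $\pH^gK_J$ has dimension at most $\delta-|J|-g/3$.

In the second case the same bound holds over $B^\circ$, by the transversality in Proposition \ref{prop:model}(2). The complex $K_J$ vanishes on the zero section, since $0^*K_J=\iota_J^!0^*K=0$ by \eqref{eq:contr}. Away from the zero section, $\mathcal V\to B$ is quasi-finite. So the remaining support has dimension at most $b-h$.

A perverse sheaf with support of dimension $e$ contributes only in degrees $\le e$. In both cases we obtain
\begin{equation}\label{eq:b2}
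H^u(T_J,\pr_!K_J)=0\qquad\text{for }u>\delta-|J|/3 .
\end{equation}
Since $\max(2(l-|J|),|J|/3)\ge2l/7$, the bounds \eqref{eq:b1} and \eqref{eq:b2} finish the proof.
\end{proof}

\begin{theorem}\label{thm:stab}
For $a<cn$ there is a Frobenius-equivariant isomorphism
\[
H_c^{b-a}(Y_0\times B^\circ,\Phi)\cong H_c^{D-a}(\cK,\Phi_\cK).
\]
\end{theorem}
\begin{proof}
Let $G$ be the extension by zero of $\Phi_\cK$ from the complement of $\cK^{>h}$. By Proposition \ref{prop:van}, we may replace $\Phi_\cK$ by $G$ on the right. Since $D>r$, the map $i$ is the inclusion of a subbundle containing the zero section. So \eqref{eq:contr} gives
\[
R\Gamma_c(\cK,G)[D]=R\Gamma_c(Y_0\times B,G')[b],\qquad\text{where } G'=i^!G[D-b]\in\pD^{\le0}.
\]
On the support of $G'$, the divisor $A$ has at most $h+1$ distinct points, and those outside $N_0$ are zeros of $\alpha$. The part of this support over $B-B^\circ$ thus has dimension at most $\max(h+1,b-h)$. It does not affect the degrees in question.

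The sheaf $G$ is equivariant under coordinate changes. By Proposition \ref{prop:model}(2), over $B^\circ$ the complex $G'$ is the extension by zero of $\Phi$ from the locus $\deg R\le h$. A second application of Proposition \ref{prop:van} concludes the proof.
\end{proof}

\subsection{Proof of the main theorems}
We return to $N=\pf+N_0$.

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
By \eqref{eq:pet} and \eqref{eq:norms} it suffices to prove
\begin{equation}\label{eq:key}
\Wh(\bc_{j,k}w)=z_{j,k}+O(C^{n+j}q^{-cn}).
\end{equation}
If $d=j+k$ is odd or less than $2n-4$, then $\Wh(\bc_{j,k}w)=z_{j,k}$ by parity and Lemma \ref{lem:diag}. So we may assume that Theorem \ref{thm:stab} applies.

Choose a multiple $M$ of $\deg\pf$ such that all geometric constituents of the perverse cohomology of $P$ are defined over $\mathbb F_{q^M}$. We work over $\mathbb F_{q^e}$ with $e\equiv1\bmod M$, so that $\pf$ remains prime. Until the last paragraph, implied constants may depend on everything except $e$.

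\emph{Legs at $\pf$.} The trace function of $P$ is the pullback of
\[
(-1)^j\sum_{j',k'}\bc_{j-j'\deg\pf,\;k-k'\deg\pf}\,t_{j',k'}\,w,
\]
where $t_{j',k'}$ lies in the Iwahori--Hecke algebra at $\pf$ and $t_{0,0}=1$. Let $(j',k')\ne(0,0)$. On a double coset of length $l$, the value of $t_{j',k'}$ is $O(|\pf|^{-1/2})$, by the support condition for an intersection complex. It is also $O(|\pf|^{-l})$, because the fibre of the stack of flags has dimension at most $j'+k'-l$. So $t_{j',k'}$ has bounded norm, and it acts by $O(|\pf|^{-1/2})$ on the twists of the Steinberg representation. Every cusp form of level $N$ has such a component at $\pf$. With Lemma \ref{lem:eis} and \eqref{eq:norms} we get
\begin{equation}\label{eq:tr}
(-1)^j\Tr(\mathrm{Frob}^e\mid\Wh P)=\Wh(\bc_{j,k}w)+O(q^{-cne}),\qquad\sum_{v\in S^\circ(\mathbb F_{q^e})}|t_P(v)|^2=O(q^{2e}).
\end{equation}
For the second bound we use $k\le n-3$, the value $\|w\|^2=q^{-e}$, and the fact that $S^\circ\to\Bun$ has one-dimensional fibres.

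\emph{Reduction to perverse degree zero.} Write $t_P=\sum_Ka_K(e)t_K$. Here the $K$ are geometrically simple, geometrically distinct perverse sheaves of weight $0$, and each $a_K(e)$ is a finite sum of terms $\pm\beta^e$. The functions $t_K$ are asymptotically orthonormal \cite[\S1.7]{Ka2}. So \eqref{eq:tr} gives $a_K(e)=O(q^e)$. Therefore the constituents of $P$ of weight greater than $2$ cancel in $t_P$. None of them occurs in $\pH^0P$, which has weights $\le0$.

The complex $\mu P$ is perverse on $B^\circ$. So a constituent $K$ of $\pH^uP$ with $u\ne0$ has $\mu K$ supported on $B-B^\circ$. By Lemma \ref{lem:mu}, $\Wh K$ lies in degrees $\le-n/24$. If $K$ has weight at most $2$, Deligne's theorem \cite{De} bounds its contribution by $O(q^{-cne})$. We may thus replace $P$ by $\pH^0P$ in the first formula of \eqref{eq:tr}.

\emph{Comparison with the local model.} The group $H^{-a}(\Wh\pH^0P)$ has weights $\le-a$. For $a<cn$ it equals $H_c^{b-a}(Y_0\times B^\circ,\Phi)$, by Lemma \ref{lem:mu}. The group $H_c^{D-a}(\cK,\Phi_\cK)$ also has weights $\le-a$, by Proposition \ref{prop:model}(4). Theorem \ref{thm:stab} now gives
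\[
\Tr(\mathrm{Frob}^e\mid\Wh P)=\Tr(\mathrm{Frob}^e\mid R\Gamma_c(\cK,\Phi_\cK)[D])+O(q^{-cne}).
\]
The divisors $A$ prime to $N$ contribute $(-1)^jz_{j,k}$ to the right side. Those meeting $N_0$ contribute zero. Over the locus $A\ge\pf$, the support of $\Phi_\cK$ has dimension at most $D-\deg\pf$, so the contribution is $O(q^{-cne})$.

We have shown that $\Wh(\bc_{j,k}w)-z_{j,k}=O(q^{-cne})$ for $e\equiv1\bmod M$. Group the terms in Lemma \ref{lem:betti} by the value of $\beta^M$. Each group with $|\beta|>q^{-cn}$ must sum to zero for all these $e$. Taking $e=1$ gives \eqref{eq:key}, with an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the logarithmic derivative of \eqref{eq:def} in $x$ at $y=x$. For $d\ge1$ this gives
\[
\sum_kk\,\bc_{d-k,k}(\pi)=-\Tr\Theta_\pi^d+O(q^{-d/2}),\qquad
\sum_kk\,z_{d-k,k}=-1_{2\mid d}+O(q^{-d/4})+O(q^{-cn}).
\]
The first sum is a sum of Hecke operators over prime powers of degree $d$. Its norm on the continuous spectrum is $O(q^{d/2})$. For $d\le n$, Lemma \ref{lem:diag} and \eqref{eq:pet} therefore show that
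\begin{equation}\label{eq:trace}
\Eh[\Tr\Theta_\pi^d]=1_{2\mid d}+O(q^{-d/4})+O(\varepsilon_n),
\end{equation}
where $\varepsilon_n\to0$ as $n\to\infty$.

Let $n<d\le\sigma r$. Then $\sigma>1$, so $q$ is large. The $L$-function without its factor at $N_0$ has degree at most $r+1$, and the factor at $\pf$ is $(1\mp q^{-\deg\pf}x^{\deg\pf})^{-1}$. So the terms with $k>r+1$ contribute $O(C^dq^{-cn})$ to the first sum. The second product in \eqref{eq:def} is $(1-xy)/(1-y^2)$ times a function bounded on $|x|,|y|\le q^{1/5}$. So the same holds for the second sum. Theorem \ref{thm:ratio} applies to the remaining terms. If the constant in the definition of $\sigma$ is small enough, then $C^dq^{-cn}$ decays exponentially in $n$. Hence \eqref{eq:trace} holds for all $d\le\sigma r$.

By Poisson summation, the sum over zeros equals $r^{-1}\sum_{d\in\mathbb Z}\hat\phi(d/r)\Tr\Theta_\pi^d$. The term $d=0$ tends to $\hat\phi(0)$. By \eqref{eq:trace}, the average of the other terms tends to $\frac12\int\hat\phi=\frac12\phi(0)$.
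\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
We may assume that $q$ is large. The test function $\phi(x)=(\sin(\pi\sigma x)/\pi\sigma x)^2$ gives
\[
\Eh[\ord_{s=1/2}L]\le\tfrac12+\tfrac1\sigma+o(1).
\]
The Atkin--Lehner involution $\cE\mapsto\cE(N/2)$ acts on each newform by its root number. It moves the support of $w$ to a different stratum, so it sends $w$ to a function orthogonal to $w$. By Lemma \ref{lem:eis}, the newforms with odd order of vanishing have harmonic weight $\frac12+O(1/q)+o(1)$. Hence those with order at least $2$ have weight at most $1/(2\sigma)+O(1/q)+o(1)$.

To remove the weights, put $\Lambda(\pi)=\sum_m\lambda_\pi(2m)q^{-\deg m}$, summed over divisors prime to $N$. On newforms, $\Lambda$ is a constant multiple of $L(1,\pi,\mathrm{Ad})$. The adjoint $L$-function is a polynomial of degree $O(n)$ satisfying the Riemann hypothesis. So we can truncate the sum at $\deg m\le n/4$, with error $O(C^nq^{-n/8})$. Lemma \ref{lem:diag} and \eqref{eq:pet} then give
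\[
\Eh[(\Lambda-1)^2]=\sum_{m\ne0}q^{-2\deg m}+o(1)=O(1/q)+o(1).
\]
By Cauchy--Schwarz, the unweighted and harmonic proportions of any set of newforms differ by $O(q^{-1/2})+o(1)$.

Finally, the eigenforms in $J_0(\pf)$ are the newforms of conductor $\pf+\infty$ whose component at $\infty$ is the untwisted Steinberg representation. Twisting by the unramified quadratic character shows that they make up exactly half of all newforms of this conductor.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCL} S. Baluyot, V. Chandee, X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.
\bibitem{Be} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen, C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
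\bibitem{Bi} P. Bieker, \emph{A higher Gross--Zagier type formula for moduli of shtukas at deeper level}, arXiv:2607.07531.
\bibitem{Br} A. Brumer, \emph{The rank of $J_0(N)$}, Ast\'erisque 228 (1995).
\bibitem{CLM} V. Chandee, X. Li, M. B. Milinovich, \emph{One-level densities of large even and odd orthogonal families of automorphic $L$-functions}, arXiv:2605.17012.
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{EVW} J. Ellenberg, A. Venkatesh, C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem{Il} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).
\bibitem{ILS} H. Iwaniec, W. Luo, P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000).
\bibitem{Ka1} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).
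\bibitem{Ka2} N. Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Studies 159, 2005.
\bibitem{KL} N. Katz, G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).
\bibitem{KS} N. Katz, P. Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. 36 (1999).
\bibitem{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{VLaf} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
\bibitem{MPPRW} J. Miller, P. Patzt, D. Petersen, O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
\bibitem{MV} I. Mirkovi\'c, K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
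\bibitem{NT} D. Nadler, J. Taylor, \emph{The Whittaker functional is a shifted microstalk}, arXiv:2206.09216.
\bibitem{Saw0} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, arXiv:1810.01303.
\bibitem{Saw1} W. Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $GL_2(\mathbb F_q(T))$ with squarefree level}, arXiv:1907.08098.
\bibitem{Saw2} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over squarefree progressions in $\mathbb F_q[t]$}, arXiv:2102.09730.
\bibitem{Ve} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).
\bibitem{Wa} V. Y. Wang, \emph{Notes on zeta ratio stabilization}, arXiv:2402.01214.
\bibitem{YZ} Z. Yun, W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions (II)}, Ann. of Math. 189 (2019).
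\end{thebibliography}

\end{document}
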